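\documentclass[11pt,letterpaper]{article}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\KL}{KL}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\sF}{\mathcal{F}}
\newcommand{\sM}{\mathcal{M}}
\newcommand{\sH}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\CCx}{\mathsf{CC}}

\title{Matrix Concentration on Fock Spaces and the Log-Rank Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
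\maketitle

\begin{abstract}
We prove that every Boolean matrix of real rank $d$ has deterministic communication complexity $O(d^{0.496})$.
To our knowledge, this is the first polynomial improvement on the square-root bound for the log-rank conjecture, due to Lovett (2014) and sharpened to $O(\sqrt d)$ by Sudakov and Tomon.
The proof rests on a new inequality of non-commutative Khintchine type.
We represent a finite set of points by operators on a symmetric Fock space, and bound its Gaussian width by a variance parameter that decreases when the set satisfies polynomial equations.
For the rows of a Boolean matrix, we estimate this parameter by applying three steps of Newton's method to the equations $a^2=a$.
\end{abstract}

\tableofcontents

\section{Introduction}

\emph{Matrix concentration inequalities} can settle questions in which no random matrix appears at first.
One encodes a combinatorial object in a family of matrices, and then learns about the object from the norm of a random linear combination.
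The basic tool is the Non-Commutative Khintchine (NCK) inequality~\cite{LPP91,Tro12}: for $d\times d$ matrices $M_i$ and i.i.d.\ standard Gaussians $g_i$,
\begin{equation}\label{eq:nck}
\E\Big\|\sum_i g_iM_i\Big\|\lesssim \sqrt{\log (2d)}\,\max\Big\{\Big\|\sum_i M_iM_i^*\Big\|,\Big\|\sum_i M_i^*M_i\Big\|\Big\}^{1/2}.
\end{equation}

Bandeira, Kunisky, Nizi\'c-Nikolac, Pesenti, and Wang~\cite{BKNPW26} recently sharpened such inequalities by passing to a Fock space.
They replace a Gaussian matrix with an \emph{equivalent operator} made of creation and annihilation operators, and compare it in the Loewner order with the number operator.
Their gain comes from the different behavior of the two orders in which an operator and its adjoint can be multiplied.
We apply this point of view to a finite set of points, and use the resulting inequality to make progress on the log-rank conjecture.

For $A\in\{0,1\}^{X\times Y}$, let $\CCx(A)$ be the deterministic communication complexity of $A$: the number of bits that two players holding $x\in X$ and $y\in Y$ must exchange to determine $A_{xy}$.
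If $A$ has rank $d$ over $\R$, then $\CCx(A)\ge\log_2 d$.
The \emph{log-rank conjecture} of Lov\'asz and Saks~\cite{LS88} asserts that $\CCx(A)\le(\log d)^{O(1)}$.
The best upper bound known to us is the following.

\begin{theorem}[Square-root bound~\cite{Lov16,ST24}]\label{thm:old}
If $A$ is a Boolean matrix of rank $d\ge2$, then $\CCx(A)\lesssim\sqrt d$.
\end{theorem}

\noindent
Lovett~\cite{Lov16} proved this with an extra factor of $\log d$, which Sudakov and Tomon~\cite{ST24} removed.

The exponent $1/2$ is a natural limit of these arguments.
A bounded matrix of rank $d$ has discrepancy at least of order $d^{-1/2}$, and one spends a constant number of bits for each gain of this size in its density.
Such steps use little about $A$ other than its rank and the size of its entries.
For real matrices that are merely sparse, the square root in the resulting bound on zero submatrices is optimal (see~\cite{Lov16,HMST24}).
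Our goal is to make essential use of the identity $A_{xy}^2=A_{xy}$.

\subsection{Main results}

\paragraph{The log-rank problem}
A \emph{rectangle} is a set $S\times T\subseteq X\times Y$, and its \emph{density} is $|S||T|/(|X||Y|)$.

\begin{theorem}[Large monochromatic rectangles]\label{thm:main}
Every Boolean matrix of rank at most $d$, where $d\ge1$, is constant on a rectangle of density at least $\exp(-Cd^{0.496})$, for a universal constant $C$.
\end{theorem}

\begin{corollary}[Communication complexity and chromatic number]\label{cor:cc}
If $A$ is a Boolean matrix of rank $d\ge2$, then
\[
\CCx(A)\lesssim d^{0.496}.
\]
A graph whose adjacency matrix has rank $d\ge 2$ has chromatic number at most $\exp(O(d^{0.496}))$.
\end{corollary}

\noindent
We have not optimized the exponent.
The conjecture itself remains far beyond what we prove.

\paragraph{Matrix concentration}
Our main tool applies to any finite set $Z\subset\R^n$ and any map $F:Z\to\R^m$.
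Let $G$ be a standard complex Gaussian vector in $\C^n$, so that $\E|G_i|^2=1$.
Define
\begin{equation}\label{eq:sigma}
\sigma(F)^2\coloneqq\max_{\zeta\in Z}\ \inf\Big\{\E|R(\zeta+G)|^2\ :\ R:\C^n\to\C^m\text{ is a polynomial map with }R|_Z=F\Big\}.
\end{equation}
The polynomial may have any degree and may depend on $\zeta$, but it must agree with $F$ on all of $Z$.
Any polynomial that vanishes on $Z$ can be added to it to cancel part of the noise.

\begin{theorem}[NCK inequality for point sets]\label{thm:fock}
If $|\zeta|^2\le k$ for all $\zeta\in Z$, and $g$ is a standard Gaussian vector in $\R^m$, then
\[
\E\max_{\zeta\in Z}\,\ip{g}{F(\zeta)}\le\sigma(F)\sqrt{2+2k\log(n+1)}.
\]
\end{theorem}

\subsection{Proof techniques}

We first reweight the rows and columns of $A$ to minimize a potential.
The potential rewards a smaller fraction of ones and smaller covariance determinants, and charges for relative entropy, at a rate $b$ slightly below $\sqrt d$.
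If the reweighted matrix is very sparse, it contains a large zero rectangle.
Otherwise it is \emph{stable}: conditioning on far fewer than $b$ bits changes little.
In particular, the rows cannot be grouped into $\exp(o(b))$ tight clusters.
We use Theorem~\ref{thm:fock} to show that they can.

To bound $\sigma(F)$, we must recover a row $a$ from noisy copies by a polynomial map that fixes every row.
Newton's method for $a^2=a$ provides such a map.
From two estimates with independent errors $\delta$ and $\delta'$, it produces an estimate whose error is $\pm\delta\delta'$ in each coordinate.
Thus the covariance kernel of the error is squared entrywise, up to signs.

The initial error is large in every coordinate, so the iteration does not converge pointwise.
However, we only need its projection on the row space, and this is governed by the off-diagonal entries of the kernel.
After one step, the estimates that follow from stability are at the threshold $k\approx\sqrt d$.
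The obstruction to a further gain is an error concentrated on about a $d^{-1/2}$ fraction of the columns.
We show that such errors are detected by a small family of fixed vectors, and that the determinants in the potential force the first step to succeed in every one of these directions.

\subsection{Related work}

\paragraph{The log-rank problem}
Nisan and Wigderson~\cite{NW95} reduced the conjecture to finding one large monochromatic rectangle, and Gavinsky and Lovett~\cite{GL14} showed that a nearly monochromatic one suffices.
We use both reductions.
The density term in our potential is a variational form of the density decrement in~\cite{ST24}; see also~\cite{Rot14}.
In the other direction, G\"o\"os, Pitassi, and Watson~\cite{GPW18} gave matrices with $\CCx(A)\ge(\log d)^{2-o(1)}$, and the analogous conjecture for approximate rank is false~\cite{CMS20}.
Barak, Kothari, and Steurer~\cite{BKS17} connected Lovett's argument with reweightings of pseudo-distributions and with quantum entanglement.

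\paragraph{Gaussian processes and codes}
Bounding the Gaussian width of a polynomial image by adding noise to its argument goes back at least to Lata\l a~\cite{Lat06}; see~\cite{BGJLR24} for recent developments.
Quantum encodings of codewords were used by Kerenidis and de Wolf~\cite{KdW04} to bound locally decodable codes.
Kothari and Manohar~\cite{KM24} compose local constraints before applying NCK to a Kikuchi matrix, which is close in spirit to our iteration.

\paragraph{Fock space methods}
The holomorphic model of the symmetric Fock space is due to Bargmann~\cite{Bar61}.
Compressing multiplication operators to a span of reproducing kernels is standard in interpolation theory~\cite{AM02}.
From~\cite{BKNPW26} we take the strategy of equivalent operators and of Loewner bounds involving the number operator, although we do not invoke the theorems of that paper.
There the Fock space models the Gaussian coefficients, whereas here it models the index set of the process.

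\subsection{Organization of the paper}

Section~\ref{sec:fock} proves Theorem~\ref{thm:fock} and describes the Newton step.
Section~\ref{sec:stable} constructs the stable reweighting.
Section~\ref{sec:variance} contains the main estimate, on the error left after one step.
Section~\ref{sec:appl} deduces Theorem~\ref{thm:main} and Corollary~\ref{cor:cc}.

\subsection{Notation}

We write $|\cdot|$ for the Euclidean norm, and $\|M\|$ and $\|M\|_F$ for the operator and Frobenius (Hilbert--Schmidt) norms.
The relation $u\lesssim v$ means $u\le Cv$, and $u\lessapprox v$ means $u\le(\log d)^Cv$, for a universal constant $C$.
Relative entropy is denoted $\KL$.

A \emph{kernel} is a real symmetric function $C(y,y')$ on a finite set.
We write $C\circ C'$ for the entrywise product, $w\otimes w$ for the kernel $w(y)w(y')$, and $fCf$ for the kernel $f(y)C(y,y')f(y')$.
By the Schur product theorem, $C\circ C'$ is increasing in each positive semidefinite factor for the Loewner order $\preceq$.

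\section{Gaussian suprema via coherent states}\label{sec:fock}

\subsection{Equivalent operators of point sets}

Let $\sF$ be the Hilbert space of entire functions on $\C^n$ with $\|f\|^2=\E|f(G)|^2<\infty$.
The monomials form an orthogonal basis.
The creation operator $\ell_i$ multiplies by the $i$th variable, its adjoint $\ell_i^*$ is the $i$th partial derivative, and the number operator $N=\sum_i\ell_i\ell_i^*$ multiplies a monomial by its degree.
For $\zeta\in\R^n$, the \emph{coherent state} $e_\zeta(u)=\exp(\zeta\cdot u-|\zeta|^2/2)$ is a unit vector.
For $f\in\sF$ and a polynomial $R$, we have
\begin{equation}\label{eq:coherent}
\ip{e_\zeta}{f}=e^{-|\zeta|^2/2}f(\zeta),\qquad
\|Re_\zeta\|^2=\E|R(\zeta+G)|^2,\qquad
\ip{e_\zeta}{Ne_\zeta}=|\zeta|^2.
\end{equation}
The first identity is the reproducing property, the second follows by completing the square, and the third follows from $\ell_i^*e_\zeta=\zeta_ie_\zeta$.

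Let $\sM$ be the span of $\{e_\zeta:\zeta\in Z\}$.
The next statement represents $F$ by operators on $\sM$.

\begin{proposition}\label{prop:equiv}
There are self-adjoint operators $H_1,\dots,H_m$ on $\sM$ such that, for all $\zeta\in Z$,
\[
\ip{e_\zeta}{H_ie_\zeta}=F_i(\zeta),\qquad \sum_{i=1}^m\|H_ie_\zeta\|^2\le\sigma(F)^2.
\]
\end{proposition}

\begin{proof}
Distinct exponentials are linearly independent, so we may define $S_i$ on $\sM$ by $S_ie_\zeta=F_i(\zeta)e_\zeta$.
Let $R$ be a polynomial map with $R|_Z=F$.
For $\zeta,\zeta'\in Z$, the reproducing property gives
\[
\ip{e_{\zeta'}}{S_i^*e_\zeta}=F_i(\zeta')\ip{e_{\zeta'}}{e_\zeta}=\ip{e_{\zeta'}}{R_ie_\zeta}.
\]
Thus $S_i^*e_\zeta$ is the orthogonal projection of $R_ie_\zeta$ on $\sM$.
Taking the infimum over $R$ and using~\eqref{eq:coherent}, we get $\sum_i\|S_i^*e_\zeta\|^2\le\sigma(F)^2$.
Also $\|S_ie_\zeta\|=|F_i(\zeta)|\le\|S_i^*e_\zeta\|$.
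So $H_i=(S_i+S_i^*)/2$ has both properties.
\end{proof}

\subsection{Proof of the NCK-type inequality}

\begin{proof}[Proof of Theorem~\ref{thm:fock}]
Let $N_\sM$ be the compression of $N$ to $\sM$, and let $t=\log(n+1)$.
By the min-max principle,
\[
\Tr e^{-tN_\sM}\le\Tr e^{-tN}=(1-e^{-t})^{-n}\le e.
\]
Lieb's concavity theorem implies that $\E\Tr\exp(H+W)\le\Tr\exp(H+\log\E e^W)$ for a fixed self-adjoint matrix $H$ and a random self-adjoint matrix $W$~\cite[Corollary~3.3]{Tro12}.
We apply this to each of the matrices $W=\alpha g_iH_i$ in turn, where $\alpha>0$, and obtain
\[
\E\Tr\exp\Big(\alpha\sum_ig_iH_i-\frac{\alpha^2}2\sum_iH_i^2-tN_\sM\Big)\le e.
\]
By Jensen's inequality, the largest eigenvalue $\omega$ of the exponent has $\E\,\omega\le1$.
Now evaluate the Loewner bound
\[
\alpha\sum_ig_iH_i\preceq\frac{\alpha^2}2\sum_iH_i^2+tN_\sM+\omega I
\]
at each $e_\zeta$.
This gives $\alpha\,\E\max_\zeta\ip{g}{F(\zeta)}\le\alpha^2\sigma(F)^2/2+tk+1$, and it remains to optimize $\alpha$.
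\end{proof}

\subsection{Estimators and Newton's method}

Fix vectors $a_x\in\{0,1\}^Y$ and points $\zeta_x\in\R^n$, indexed by $x\in X$.

\begin{definition}
An \emph{estimator using $j$ copies} is a polynomial map $R:(\C^n)^j\to\C^Y$ with real coefficients such that $R(\zeta_x,\dots,\zeta_x)=a_x$ for every $x\in X$.
Its \emph{error at $x$} is
\[
\delta=R(\zeta_x+G_1,\dots,\zeta_x+G_j)-a_x,
\]
where the $G_i$ are independent copies of $G$.
Its \emph{error kernel at $x$} is $C(y,y')=\E\,\delta(y)\overline{\delta(y')}$.
\end{definition}

\noindent
The error has mean zero because $R$ is holomorphic.
The error kernel is positive semidefinite, and it is real because $G$ and $\overline G$ have the same law.

\begin{lemma}[Combining estimators]\label{lem:newton}
Fix $x\in X$ and put $s=2a_x-1\in\{\pm1\}^Y$.
Let $R,R'$ be estimators using $j,j'$ copies, with error kernels $C,C'$ at $x$.
There are estimators using $j+j'$ copies whose error kernels at $x$ are, respectively,
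\begin{enumerate}
\item equal to $s(C\circ C')s$;
\item at most $C$ and at most $C'$ in the Loewner order.
\end{enumerate}
\end{lemma}

\begin{proof}
Evaluate $R$ and $R'$ on disjoint sets of variables, so that their errors $\delta,\delta'$ are independent.
For the first claim take
\[
\tfrac12(R+R')-\tfrac12s\,(2RR'-R-R'),
\]
with entrywise products.
This is an estimator because every $a_{x'}$ is Boolean.
At $x$, the last bracket equals $s(\delta+\delta')+2\delta\delta'$, so the error is $-s\delta\delta'$.

For the second claim take $R-T(R-R')$, where $T=C(C+C')^+$ and $+$ denotes the pseudoinverse.
Its error $\delta''$ is uncorrelated with $\delta-\delta'$.
Both $\delta$ and $\delta'$ differ from $\delta''$ by a linear image of $\delta-\delta'$, so their covariances dominate that of $\delta''$.
\end{proof}

\section{Stable reweightings of a low-rank matrix}\label{sec:stable}

From now on, $d$ exceeds a large universal constant, $A\in\{0,1\}^{X\times Y}$ has rank at most $d$, and at most half of its entries are ones.
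We use the parameters
\begin{equation}\label{eq:params}
\tau=d^{1/240},\qquad b=\frac{\sqrt d}{\tau}=\tau^{119},\qquad L=\frac db,\qquad \beta=\tau^{-17}=b^{-1/7},\qquad\eps=d^{-10}.
\end{equation}

\subsection{The potential}

Choose a basis of rows spanning a parallelepiped of maximal volume.
By Cramer's rule, every row has coordinates in $[-1,1]$ in this basis.
Padding with zeros, we obtain $A_{xy}=\ip{u_x}{v_y}$ with $u_x,v_y\in[-1,1]^d$.
For probability measures $\mu$ on $X$ and $\nu$ on $Y$, put
\[
p(\mu,\nu)=\E_{\mu\otimes\nu}A_{xy},\qquad\Sigma_\mu=\Cov_\mu(u)+\eps I,\qquad\Sigma_\nu=\Cov_\nu(v)+\eps I.
\]
Let $\mu_0,\nu_0$ be the uniform measures, and define
\[
\Phi(\mu,\nu)=b\log\big(p(\mu,\nu)+d^{-2}\big)+\frac{\log\det\Sigma_\mu+\log\det\Sigma_\nu}{L\log^2d}+\KL(\mu\|\mu_0)+\KL(\nu\|\nu_0).
\]

We fix a minimizer $(\mu,\nu)$ of $\Phi$ and write $p=p(\mu,\nu)$.
The eigenvalues of $\Sigma_\mu$ and $\Sigma_\nu$ always lie in $[\eps,2d]$, so the determinant term varies by only $O(b/\log d)$.
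Comparison with $(\mu_0,\nu_0)$ gives
\begin{equation}\label{eq:budget}
p\le0.51,\qquad\KL(\mu\|\mu_0)+\KL(\nu\|\nu_0)\le3b\log d.
\end{equation}
Theorem~\ref{thm:main} will follow quickly from the next statement.

\begin{proposition}\label{prop:sparse}
The minimizer satisfies $p\le1/(100d)$.
\end{proposition}

\noindent
Until the end of Section~\ref{sec:contradiction}, we assume for a contradiction that $p>1/(100d)$.
We set
\[
\theta=p/b,\qquad\text{so that}\qquad\theta\ge d^{-2}\quad\text{and}\quad L\theta=p\tau^2.
\]

\subsection{Consequences of minimality}

Let $p_x=\E_\nu A_{xy}$ and $p_y=\E_\mu A_{xy}$ be the row and column means.
Define
\[
\xi_x=\Sigma_\mu^{-1/2}(u_x-\E_\mu u),\qquad\eta_y=\Sigma_\nu^{-1/2}(v_y-\E_\nu v),\qquad D=\Sigma_\mu^{1/2}\Sigma_\nu^{1/2},\qquad\psi_y=D\eta_y.
\]
Then $\E_\mu\xi\xi^\top=I-\eps\Sigma_\mu^{-1}$ and $\E_\nu\eta\eta^\top=I-\eps\Sigma_\nu^{-1}$.
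The doubly centered matrix is
\[
A^\circ_{xy}\coloneqq A_{xy}-p_x-p_y+p=\ip{\xi_x}{\psi_y}\in[-2,2].
\]
We write $A^\circ(\mu',\nu')$, $A^\circ(x,\nu')$, and $A^\circ(\mu',y)$ for its averages under other measures $\mu',\nu'$.
Finally, let
\[
X_0=\{x:|p_x-p|\le p/\log d\},\qquad Y_0=\{y:|p_y-p|\le p/\log d\}.
\]

\begin{lemma}[Stability]\label{lem:stable}
The following statements hold, as do their analogs with rows and columns exchanged.
\begin{enumerate}
\item $\mu(X\setminus X_0)\le d^{-100}$.
\item For every probability measure $\nu'$, we have $\E_\mu|A^\circ(x,\nu')|\lesssim\theta\,(1+\KL(\nu'\|\nu))$.
\item For every real $d\times d$ matrix $M$ and every $h\ge1$,
\[
\big\|\xi^\top M\xi-\E_\mu\xi^\top M\xi\big\|_{L^h(\mu)}\lessapprox\sqrt{hL}\,\|M\|_F+hL\,\|M\|.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The entropy terms have infinite slope at the boundary of the simplex and the other terms are smooth.
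Hence $\mu$ and $\nu$ have full support, and the derivative of $\Phi$ vanishes at $(\mu,\nu)$.
For any $\mu',\nu'$, the nonnegative number $\Phi(\mu',\nu')-\Phi(\mu,\nu)$ is therefore the sum of the first-order Taylor remainders of the terms of $\Phi$.

Put $\varphi(t)=t-\log(1+t)$, $\tilde p=p+d^{-2}\le2p$, and $p'=p(\mu',\nu')$.
The remainder of $\KL(\cdot\|\mu_0)$ is $\KL(\mu'\|\mu)$.
Since $p(\cdot,\cdot)$ is bilinear, the remainder of $\log(p+d^{-2})$ is $A^\circ(\mu',\nu')/\tilde p-\varphi((p'-p)/\tilde p)$.
With $\Delta=\E_{\mu'}\xi\xi^\top-\E_\mu\xi\xi^\top$, we have $\Sigma_{\mu'}\preceq\Sigma_\mu^{1/2}(I+\Delta)\Sigma_\mu^{1/2}$, and the linear term of $\log\det\Sigma_\mu$ is $\Tr\Delta$.
Its remainder is thus at most $-\Tr\varphi(\Delta)$.
Likewise, the remainder of $\log\det\Sigma_\nu$ is nonpositive.
Altogether,
\begin{equation}\label{eq:master}
b\,\varphi\Big(\frac{p'-p}{\tilde p}\Big)-\frac b{\tilde p}A^\circ(\mu',\nu')+\frac{\Tr\varphi(\Delta)}{L\log^2d}\le\KL(\mu'\|\mu)+\KL(\nu'\|\nu).
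\end{equation}
We will use that $\varphi(t)\ge\frac14\min(t^2,|t|)$ and that $A^\circ(\mu',\nu)=0$.

For the first claim, take $\nu'=\nu$ and condition $\mu$ on one of the sets $\{\pm(p_x-p)>p/\log d\}$.
By~\eqref{eq:master}, each has measure at most $\exp(-b/(16\log^2d))$.

For the second, let $f(x)$ be the sign of $A^\circ(x,\nu')$, and let $\mu'$ have density $1-\frac12(f-\E_\mu f)\in[0,2]$ with respect to $\mu$.
Then $\KL(\mu'\|\mu)\le\log2$ and $A^\circ(\mu',\nu')=-\frac12\E_\mu|A^\circ(x,\nu')|$, so~\eqref{eq:master} applies.

For the third, condition $\mu$ on any set of measure at least $e^{-t}$ and take $\nu'=\nu$.
Then $\Tr\varphi(\Delta)\lessapprox tL$.
Separating the eigenvalues of $\Delta$ below and above $1$ gives
\[
|\Tr(M\Delta)|\lessapprox\sqrt{tL}\,\|M\|_F+tL\,\|M\|.
\]
So the centered quadratic form exceeds this bound in absolute value with probability at most $2e^{-t}$.
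Integrating this tail bound proves the claim.
\end{proof}

On $X_0\times Y_0$ we have $p_x+p_y-p=(1+o(1))p\le0.52$.
Together with the first part of the lemma, this shows that for $x\in X_0$ and $y\in Y_0$,
\begin{equation}\label{eq:margin}
|A^\circ_{xy}|\ge\frac p2,\qquad\int_{Y_0}(A^\circ_{xy'})^2\,d\nu(y')\ge\frac p{10},\qquad\int_X(A^\circ_{x'y})^2\,d\mu(x')\ge\frac p{10}.
\end{equation}

\subsection{The column kernel}

Let $\sH$ be the real space $L^2(Y_0,\nu)$.
Unless another measure is specified, integrals and the norms $\|\cdot\|_2,\|\cdot\|_4$ refer to $\nu$ restricted to $Y_0$.
We identify kernels with integral operators on $\sH$, so that $\Tr C=\int C(y,y)$ and $\|C\|_F^2=\iint C^2$.
The kernel of interest is
\[
K(y,y')=\ip{\psi_y}{\psi_{y'}}=\E_\mu\big[A^\circ_{xy}A^\circ_{xy'}\big]+\eps\ip{v_y-\E_\nu v}{v_{y'}-\E_\nu v}.
\]
It has rank at most $d$, and $|K|\le5$.
The last term is positive semidefinite and at most $4d^{-9}$ in absolute value.

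Call $T\subseteq Y$ \emph{large} if $\nu(T)\ge d^{-101}$.
Let $\nu_T$ be $\nu$ conditioned on $T$, and let $\psi_T=\E_{\nu_T}\psi$.
For a function $f$ on $Y$, put
\[
\|f\|_*=\max_{T\text{ large}}|\E_{\nu_T}f|.
\]
Neither of the sets $\{\pm f>\|f\|_*\}$ can be large, so
\begin{equation}\label{eq:star}
\nu\big(|f|>\|f\|_*\big)\le d^{-100}.
\end{equation}
We use~\eqref{eq:star} to replace $|f|$ by $\|f\|_*$ inside integrals.
Each time, the integrand is at most $d^{30}$ and the asserted bound is at least $d^{-20}$, so the exceptional set is negligible.

\begin{lemma}[Kernel bounds]\label{lem:kernel}
For every large $T$, every $z\in\R^d$, and every $y'\in Y$,
\[
|\psi_T|\lessapprox\sqrt\theta,\qquad\|\ip z\psi\|_*\lessapprox\sqrt\theta\,|z|,\qquad\|K(\cdot,y')\|_*\lessapprox\theta.
\]
Moreover,
\[
\|D\|\lessapprox\theta,\qquad\|\ip z\psi\|_2\lessapprox\theta|z|,\qquad\|K\|_F\lessapprox\theta\sqrt p,\qquad\|K\circ K\|_F\lessapprox\theta^2\sqrt p,\qquad 1\lessapprox L\theta.
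\]
\end{lemma}

\begin{proof}
Both $|\psi_T|^2$ and $|\E_{\nu_T}K(\cdot,y')|$ are at most $2\E_\mu|A^\circ(x,\nu_T)|+4d^{-9}$.
So the first line follows from the second part of Lemma~\ref{lem:stable}.

Let $\varsigma$ be the norm of $A^\circ$ as a bilinear form on $L^2(\mu)\times L^2(\nu)$.
Removing the two regularizations one at a time gives $\|D\|^2\le\varsigma^2+4\eps d$.
We claim that $\varsigma\lessapprox\theta$, and may assume $\varsigma\ge d^{-2}$.
The top unit singular functions $f,g$ are then bounded by $2d^2$.
By Lemma~\ref{lem:stable}, for all sets $S,T$,
\[
\big|\E_{\mu\otimes\nu}[1_S1_TA^\circ]\big|\lesssim\theta\,q\log(e/q),\qquad q=\min\{\mu(S),\nu(T)\}.
\]
Apply this to the level sets $\{\pm f>t\}$ and $\{\pm g>t'\}$, for which $q\le\min\{1,t^{-2},t'^{-2}\}$.
Integrating over $0\le t,t'\le2d^2$ gives $\varsigma\lesssim\theta\log^2d$, as claimed.

Since $\E_\nu\eta\eta^\top\preceq I$, we get $\|\ip z\psi\|_2\le\|D\||z|$ and $\|K\|\lessapprox\theta^2$.
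Centering does not increase the $L^2$ norm, so $\Tr K\le2p$, while $\Tr K\ge p/20$ by~\eqref{eq:margin}.
Thus $\|K\|_F^2\le\|K\|\Tr K\lessapprox\theta^2p$, and~\eqref{eq:star} gives the bound on $K\circ K$.
Finally, $p/20\le d\|K\|\lessapprox d\theta^2=pL\theta$.
\end{proof}

The vectors $\psi_T$ may have norm about $\sqrt\theta$, but they can be approximated more closely than that from a few sample columns.

\begin{lemma}[Sampling]\label{lem:sample}
Let $m=\lceil\beta^{-2}\log^2d\rceil$.
There are vectors $\phi_{\mathbf y}\in\R^d$, indexed by $\mathbf y\in Y^m$, such that for every large $T$ the bound
\[
|\phi_{\mathbf y}-\psi_T|\lessapprox\sqrt{\beta\theta}
\]
holds on a set of $\mathbf y$ of $\nu^{\otimes m}$-measure at least $\frac12d^{-101m}$.
\end{lemma}

\begin{proof}
Put $\hat f(x)=\frac1m\sum_iA^\circ_{xy_i}$, $f_{\mathbf y}=\hat f\cdot1\{|\hat f|>2\beta\}$, and $\phi_{\mathbf y}=\E_\mu[f_{\mathbf y}\xi]$.
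Given $T$, let $f(x)=A^\circ(x,\nu_T)=\ip{\xi_x}{\psi_T}$.
Then $\E_\mu[f\xi]=\psi_T-\eps\Sigma_\mu^{-1}\psi_T$, and the last term has norm at most $2\sqrt{\eps d}$.
Since $\E_\mu\xi\xi^\top\preceq I$, it follows that
\[
|\phi_{\mathbf y}-\psi_T|\le\|f_{\mathbf y}-f\|_{L^2(\mu)}+2\sqrt{\eps d}.
\]
At a point where $|\hat f-f|\le\beta$, we have $|f_{\mathbf y}-f|\le3\beta$, and $f_{\mathbf y}=0$ if $|f|\le\beta$.
At such a point, therefore, $(f_{\mathbf y}-f)^2\le9\beta|f|$.
Draw $\mathbf y$ from $\nu_T^{\otimes m}$.
By Hoeffding's inequality and Lemma~\ref{lem:stable},
\[
\E_{\mathbf y}\|f_{\mathbf y}-f\|_{L^2(\mu)}^2\le9\beta\,\E_\mu|f|+32e^{-m\beta^2/8}\lessapprox\beta\theta.
\]
We conclude by Markov's inequality and $\nu^{\otimes m}\ge d^{-101m}\nu_T^{\otimes m}$.
\end{proof}

\section{Variance bounds under Boolean relations}\label{sec:variance}

We now choose the points $\zeta_x$ and bound the error kernel after one Newton step.
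Write $a_x,a_x^\circ\in\sH$ for the rows of $A,A^\circ$ restricted to $Y_0$.
Put $\bar a(y)=p_y$, $r_x=p_x-p$, and $s_x=2a_x-1$.
Then
\begin{equation}\label{eq:affine}
a_x=\bar a+r_x+a_x^\circ,\qquad a_x^\circ=\ip{\xi_x}\psi=\tfrac12s_x+(\tfrac12-r_x)-\bar a,\qquad\E_\mu\,a_x^\circ\otimes a_x^\circ\preceq K.
\end{equation}

\subsection{The embedding and the first Newton step}

Set
\[
k=\frac b{\log^3d},\qquad\kappa=\beta\theta^2,\qquad\lambda=\frac{\theta^2}{\beta d},
\]
and note that $d/k\lessapprox L$.
Let $V\subseteq\sH$ be spanned by the constants and the coordinates of $\psi$.
Let $\Pi$ be the orthogonal projection whose kernel is the sum of $V$, $\bar aV$, and the eigenspaces of $K\circ K$ with eigenvalue greater than $\lambda$.
Define a linear map
\[
\Lambda:\R^d\otimes\R^d\to\sH,\qquad\Lambda(z'\otimes z)=\Pi\big(\ip{z'}\psi\ip z\psi\big).
\]
Then $\Lambda\Lambda^*=\Pi(K\circ K)\Pi$, so $\|\Lambda\|^2\le\lambda$.
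Define positive semidefinite $d\times d$ matrices $B_x,B,H$ by
\[
z^\top B_xz=\|\Lambda(\xi_x\otimes z)\|_2^2,\qquad B=\E_\mu B_x,\qquad z^\top Hz=\E_\mu\big\|(I-\Pi)(a_x^\circ\ip z\psi)\big\|_2^2.
\]
By~\eqref{eq:affine} and Lemma~\ref{lem:kernel},
\begin{equation}\label{eq:trH}
\Tr H\le\Tr\big((I-\Pi)(K\circ K)\big)\le\frac{\|K\circ K\|_F^2}\lambda+2(d+1)\lambda\lessapprox d\kappa.
\end{equation}

Let $J$ be the spectral projection of $B$ on $[\kappa,\infty)$, and let $J^\perp=I-J$.
Define $\Gamma\succ0$ and $\zeta_x\in\R^{d+1}$ by
\[
\Gamma^{-1}=\frac kd\,I+\frac k{d\kappa+\Tr H}\,J^\perp HJ^\perp,\qquad\zeta_x=\Big(\Gamma^{-1/2}\xi_x,\ \frac{\sqrt k}p\,r_x\Big).
\]
The second term in $\Gamma^{-1}$ lowers the noise in a few directions where the Newton step may be ineffective.
It costs little, since $\Tr\Gamma^{-1}\le2k$.

The affine map $(u,u_0)\mapsto\bar a+pu_0/\sqrt k+\psi^\top\Gamma^{1/2}u$ is an estimator using one copy.
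Its error kernel at every $x$ is
\[
C_0(y,y')=\psi_y^\top\Gamma\psi_{y'}+\frac{p^2}k,\qquad\text{and}\qquad C_0\preceq\bar C,\quad\text{where }\bar C(y,y')=\frac dkK(y,y')+\frac{p^2}k.
\]
Applying the two parts of Lemma~\ref{lem:newton} in turn gives, for each $x$, an estimator using three copies whose error kernel $C_x$ at $x$ satisfies
\begin{equation}\label{eq:Cx}
0\preceq C_x\preceq C_0,\qquad s_xC_xs_x\preceq\bar C\circ\bar C.
\end{equation}
The rest of this section proves the following estimate, using no property of $C_x$ other than~\eqref{eq:Cx}.

\begin{proposition}[Error after one step]\label{prop:fourth}
There is a set $X_1\subseteq X_0$ with $\mu(X_1)\ge1/2$ such that every $x\in X_1$ satisfies
\[
|\zeta_x|^2\le21k\qquad\text{and}\qquad\iint C_x(y,y')^4\lessapprox\frac p{\tau^3b}.
\]
\end{proposition}

\subsection{The diagonal of the error kernel}

\begin{lemma}\label{lem:diag}
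For all $x$ in a subset of $X_0$ of measure at least $0.8$, we have $\int C_x(y,y)^2\lessapprox\tau^{10}/p$.
\end{lemma}

\begin{proof}
We first bound the trace.
Fix $x\in X_0$ and write $a=a_x^\circ$.
By~\eqref{eq:affine} and~\eqref{eq:Cx},
\[
aC_xa\preceq3U,\qquad\text{where }U=\bar C\circ\bar C+\bar C+\bar a\bar C\bar a.
\]
The kernel $U$ does not depend on $x$.
Lemma~\ref{lem:kernel} gives $\|\bar C\|_F\lessapprox L\theta\sqrt p$ and $\|\bar C(\cdot,y')\|_*\lessapprox L\theta$.
Since $1\lessapprox L\theta$, it follows that
\[
\|U\|_F\lessapprox(L\theta)^2\sqrt p=p^{5/2}\tau^4.
\]

Let $Q=a\bar Ca$ and $P=\bar C(\bar C+\eps I)^{-1}$.
As $a^2\ge p^2/4$ by~\eqref{eq:margin},
\[
Q(Q+\eps I)^{-1}=a\bar C^{1/2}\big(\bar C^{1/2}a^2\bar C^{1/2}+\eps I\big)^{-1}\bar C^{1/2}a\preceq\frac4{p^2}\,aPa.
\]
Split the identity as $Q(Q+\eps I)^{-1}+\eps(Q+\eps I)^{-1}$.
We use $aC_xa\preceq3U$ against the first term and $aC_xa\preceq Q$ against the second, to get
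\[
\frac{p^2}4\Tr C_x\le\Tr(aC_xa)\le\frac{12}{p^2}\Tr(aPa\,U)+(d+1)\eps.
\]
The average of $aPa$ over all rows is at most $K\circ P$ in the Loewner order.
We have $\|P\|_F^2\le d+1$, and the entries of $P$ are at most $d^{11}$ in absolute value because $0\preceq P\preceq\bar C/\eps$.
Hence~\eqref{eq:star} gives $\|K\circ P\|_F\lessapprox\theta\sqrt d=p\tau$, and
\[
\int_{X_0}\Tr C_x\,d\mu\lesssim p^{-4}\|K\circ P\|_F\|U\|_F+1\lessapprox p^{-1/2}\tau^5\eqqcolon t.
\]
By Markov's inequality, $\Tr C_x\lessapprox t$ on a subset of $X_0$ of measure at least $0.8$.

Fix such an $x$.
Since $C_x\preceq C_0$, we can write $C_x=\sum_jw_j\otimes w_j$ with $w_j=\ip{z_j}\psi+c_j$, where $W=\sum_jz_jz_j^\top\preceq\Gamma$ and $\sum_jc_j^2\le p^2/k$.
Put $M=D^\top WD$ and $q(y)=\eta_y^\top M\eta_y=\sum_j\ip{z_j}{\psi_y}^2$.
On $Y_0$ we have $C_x(y,y)\le2q(y)+1$ and $q(y)\le2C_x(y,y)+1$, and $q\le d$ everywhere.
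Thus $\E_\nu q\lessapprox t$, and
\[
\Tr M=\E_\nu q+\eps\Tr(W\Sigma_\mu)\lessapprox t,\qquad L\|M\|\lessapprox(L\theta)^2\le t.
\]
As $\|M\|_F^2\le\|M\|\Tr M$, the third part of Lemma~\ref{lem:stable}, for columns and with $h=2$, gives $\|q\|_{L^2(\nu)}\lessapprox t$.
\end{proof}

\subsection{Delocalization of the error}

We next show that $B_x$ acts on any fixed vector almost as its mean does, with very high probability.

\begin{lemma}\label{lem:vector}
For every $e\in\R^d$ and $1\le h\le b$,
\[
\big\|\,|(B_x-B)e|\,\big\|_{L^h(\mu)}\lessapprox\lambda d\sqrt{h/b}\;|e|.
\]
\end{lemma}

\begin{proof}
Assume $|e|=1$ and put $\rho=h/b$, so that $hL=\rho d$.
Write $\Lambda_z=\Lambda(\,\cdot\otimes z)$, and write $\Lambda_i$ when $z$ is the $i$th standard basis vector.
The $i$th coordinate of $B_xe$ is $\xi_x^\top M_i\xi_x$, where $M_i=\Lambda_i^*\Lambda_e$.
We have
\[
\sum_iM_i^\top M_i=\Lambda_e^*\Lambda\Lambda^*\Lambda_e\preceq\lambda^2I.
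\]
In the other order we only know that $\sum_iM_iM_i^\top$ has trace at most $d\lambda^2$.
Let $P$ be its spectral projection on $(\lambda^2/\rho,\infty)$, which has rank at most $\rho d$.
We treat $PM_i$ and $(I-P)M_i$ separately.

The vector $(\xi^\top PM_i\xi)_i$ has norm at most $\lambda|P\xi||\xi|$.
By Lemma~\ref{lem:stable}, the $L^h(\mu)$ norms of $|P\xi|^2$ and $|\xi|^2$ are $\lessapprox\rho d$ and $\lessapprox d$, respectively.
So this vector and its mean have $L^h(\mu)$ norm $\lessapprox\lambda d\sqrt\rho$.

Let $f$ be the vector $(\xi^\top(I-P)M_i\xi)_i$ minus its mean, and let $M_g=\sum_ig_i(I-P)M_i$ for standard Gaussians $g_i$.
Then $\E\|M_g\|_F\le\lambda\sqrt d$, and $\E\|M_g\|\lessapprox\lambda/\sqrt\rho$ by~\eqref{eq:nck}.
Since $|f|=\sqrt{\pi/2}\,\E_g|\ip gf|$, Minkowski's inequality and Lemma~\ref{lem:stable} give
\[
\big\|\,|f|\,\big\|_{L^h(\mu)}\lessapprox\sqrt{\rho d}\;\E\|M_g\|_F+\rho d\;\E\|M_g\|\lessapprox\lambda d\sqrt\rho.\qedhere
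\]
\end{proof}

If $w\otimes w\preceq C_0$, then Lemma~\ref{lem:kernel} alone gives $\|w\|_4^4\lessapprox L^2\theta^3$.
The next lemma gains a factor of $\beta/p$.
This gain is what takes us below $\sqrt d$.

\begin{lemma}\label{lem:deloc}
For all $x$ outside a set of $\mu$-measure $o(1)$, every $w\in\sH$ with $w\otimes w\preceq C_x$ satisfies
\[
\|w\|_4^4\lessapprox\frac{\beta L^2\theta^3}p=\frac{\beta p^2\tau^4}b.
\]
\end{lemma}

\begin{proof}
\emph{The exceptional rows.}
Take $m$ and $\phi_{\mathbf y}$ from Lemma~\ref{lem:sample}, and let $h=m\log^2d\lessapprox\beta^{-2}$.
Let $e_{\mathbf y}$ be the vector in the range of $J$ with $Be_{\mathbf y}=J\phi_{\mathbf y}$, so that $|e_{\mathbf y}|\le|\phi_{\mathbf y}|/\kappa$.
Note that
\[
\frac{\lambda d}\kappa\sqrt{\frac hb}\lessapprox\beta^{-2}\beta^{-1}\beta^{7/2}=\sqrt\beta.
\]
By Lemma~\ref{lem:vector} and Markov's inequality, for each $\mathbf y$ the bound
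\begin{equation}\label{eq:goodsample}
|(B_x-B)e_{\mathbf y}|\lessapprox\sqrt\beta\,|\phi_{\mathbf y}|
\end{equation}
fails with $\mu$-probability at most $e^{-h}$.
By Fubini's theorem, for all $x$ outside a set of measure $e^{-h/2}$, it fails on a set of $\mathbf y$ of $\nu^{\otimes m}$-measure at most $e^{-h/2}<\frac12d^{-101m}$.
Fix such an $x$.
Then for every large $T$ there is a $\mathbf y$ satisfying both~\eqref{eq:goodsample} and the conclusion of Lemma~\ref{lem:sample}.

\emph{The constraints on $w$.}
As $w\otimes w\preceq C_0$, we have $w=\ip z\psi+c$ with $z^\top\Gamma^{-1}z\le1$ and $c^2\le p^2/k$.
In particular, $|z|^2\le d/k\lessapprox L$.
Since $\Pi$ annihilates $V$ and $\bar aV$, equation~\eqref{eq:affine} gives $\Pi(s_xw)=2\Lambda(\xi_x\otimes z)$.
For the same reason, $\Pi(\bar C\circ\bar C)\Pi=(d/k)^2\Lambda\Lambda^*$.
The second inequality in~\eqref{eq:Cx} thus implies
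\begin{equation}\label{eq:soft}
\|\Lambda(\xi_x\otimes z)\|_2\lessapprox L\sqrt\lambda.
\end{equation}
Write $w=w_1+w_2+c$, where $w_1=\ip{Jz}\psi$ and $w_2=\ip{J^\perp z}\psi$.
The constant satisfies the required bound, because $c^4\lessapprox p^4/b^2$ and $1/b\le\beta$.

\emph{The term $w_1$.}
Given a large $T$, choose $\mathbf y$ as above.
Then $|\phi_{\mathbf y}|\lessapprox\sqrt\theta$ by Lemmas~\ref{lem:kernel} and~\ref{lem:sample}.
We decompose
\[
\E_{\nu_T}w_1=\ip{Jz}{\psi_T-\phi_{\mathbf y}}+\ip z{(B-B_x)e_{\mathbf y}}+\ip z{B_xe_{\mathbf y}}.
\]
The first two terms are $\lessapprox\sqrt{\beta L\theta}$ in absolute value.
For the third, we have $\|\Lambda(\xi_x\otimes e_{\mathbf y})\|_2\le2\|\ip{e_{\mathbf y}}\psi\|_2\lessapprox\theta^{3/2}/\kappa$.
With~\eqref{eq:soft}, this gives
\[
|\ip z{B_xe_{\mathbf y}}|\lessapprox\frac{L\sqrt\lambda\,\theta^{3/2}}\kappa=\frac{\sqrt{L\theta}}{\beta^{3/2}\sqrt b}=\beta^2\sqrt{L\theta}.
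\]
Hence $\|w_1\|_*^2\lessapprox\beta L\theta$.
Since $\|w_1\|_2^2\lessapprox L\theta^2$, we obtain $\|w_1\|_4^4\lessapprox\beta L^2\theta^3$.

\emph{The term $w_2$.}
By~\eqref{eq:margin}, the definitions of $J$ and $\Gamma$, and~\eqref{eq:trH},
\[
\frac p{10}\|w_2\|_2^2\le\E_{x'\sim\mu}\|a_{x'}^\circ w_2\|_2^2=z^\top J^\perp(B+H)J^\perp z\le\kappa|z|^2+\frac{d\kappa+\Tr H}k\lessapprox L\kappa.
\]
Also $\|w_2\|_*^2\lessapprox L\theta$ by Lemma~\ref{lem:kernel}.
Therefore $\|w_2\|_4^4\lessapprox L^2\theta\kappa/p=\beta L^2\theta^3/p$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:fourth}]
We have $\E_\mu|\Gamma^{-1/2}\xi|^2\le2k$, so $|\Gamma^{-1/2}\xi_x|^2\le20k$ with probability at least $0.9$.
Let $X_1$ consist of the rows in $X_0$ that satisfy this bound and the conclusions of Lemmas~\ref{lem:diag} and~\ref{lem:deloc}.
Then $\mu(X_1)\ge1/2$, and $|\zeta_x|^2\le21k$ on $X_1$.

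If $C_x(y',y')>0$, then $w=C_x(\cdot,y')/\sqrt{C_x(y',y')}$ satisfies $w\otimes w\preceq C_x$ by Cauchy--Schwarz.
Otherwise $C_x(\cdot,y')=0$.
So for $x\in X_1$,
\[
\iint C_x^4\le\Big(\sup_{w\otimes w\preceq C_x}\|w\|_4^4\Big)\int C_x(y',y')^2\lessapprox\frac{\beta p^2\tau^4}b\cdot\frac{\tau^{10}}p=\frac p{\tau^3b}.\qedhere
\]
\end{proof}

\section{Applications of the variance bounds}\label{sec:appl}

\subsection{Clustering the rows}\label{sec:contradiction}

\begin{proof}[Proof of Proposition~\ref{prop:sparse}]
We continue to assume $p>1/(100d)$.
Let $P$ be the spectral projection of $K$ on $[p/(d\log d),\infty)$, and put
\[
F(x)=P(a_x-\bar a)=P(a_x^\circ+r_x)\in\sH.
\]
By~\eqref{eq:affine}, $\E_\mu\|(I-P)a_x^\circ\|_2^2\le\Tr((I-P)K)\le p/\log d$.
On $X_1$ we have $|r_x|\le p/\log d$ and, by~\eqref{eq:margin}, $\|a_x^\circ\|_2^2\ge p/10$.
Consequently
\begin{equation}\label{eq:lower}
\int_{X_1}\|F(x)\|_2^2\,d\mu\gtrsim p.
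\end{equation}

Regard $F$ as a function on $Z=\{(\zeta_x,\dots,\zeta_x):x\in X_1\}\subset(\R^{d+1})^{12}$.
This is legitimate because $\zeta_x$ determines $a_x$.
For $x\in X_1$, start from the estimator with error kernel $C_x$ and apply the first part of Lemma~\ref{lem:newton} twice.
The result uses twelve copies and has error kernel $s_x(y)C_x(y,y')^4s_x(y')$ at $x$.
Let $\delta$ be its error.
Since $P\preceq(d\log d/p)K$, Lemma~\ref{lem:kernel} and Proposition~\ref{prop:fourth} give
\[
\E\|P\delta\|_2^2\le\frac{d\log d}p\iint|K|\,C_x^4\lessapprox\frac{d\theta}p\cdot\frac p{\tau^3b}=\frac p\tau.
\]
For large $d$, the factor $\tau$ absorbs the logarithms.
Since also $\|F(x)\|_2^2\le\|a_x-\bar a\|_2^2\lesssim p$, we conclude that $\sigma(F)^2\lesssim p$.
By Theorem~\ref{thm:fock}, the set $F(X_1)$ has Gaussian width $O(\sqrt{pk\log d})$.

Sudakov's inequality~\cite[Theorem~3.18]{LT91} states that a set of Gaussian width $w$ can be covered by $\exp(O(w^2/r^2))$ balls of radius $r$.
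Taking $r^2=p/\log d$, we partition $X_1$ into at most $e^h$ cells, each mapped by $F$ into one such ball, where
\[
h\lesssim k\log^2d=\frac b{\log d}.
\]
For a cell $S$, let $\mu_S$ be the conditional measure.
Since $|A^\circ|\le2$, Lemma~\ref{lem:stable} gives
\[
\E_{\mu_S}\|F\|_2^2\le r^2+2\|A^\circ(\mu_S,\cdot)\|_2^2+\frac{2p^2}{\log^2d}\lesssim\frac p{\log d}+\theta\Big(1+\log\frac1{\mu(S)}\Big).
\]
Multiply by $\mu(S)$ and sum, using $\sum_S\mu(S)\log(1/\mu(S))\le h+1$.
We obtain
\[
\int_{X_1}\|F(x)\|_2^2\,d\mu\lesssim\frac p{\log d}+\theta(h+2)\lesssim\frac p{\log d},
\]
which contradicts~\eqref{eq:lower} for large $d$.
\end{proof}

\subsection{Monochromatic rectangles}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
A Boolean matrix of rank at most $d$ has at most $2^d$ distinct rows and at most $2^d$ distinct columns, so we may assume $d$ is large.
Exchanging zeros and ones raises the rank by at most one, so we may also assume that at most half the entries are ones.
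Take the minimizer $(\mu,\nu)$ of Section~\ref{sec:stable}.
By Proposition~\ref{prop:sparse}, $p\le1/(100d)$.

We now use the argument of~\cite{GL14}.
The set $S=\{x:p_x\le1/(2d)\}$ has $\mu(S)\ge1/2$ by Markov's inequality.
Choose at most $d$ rows in $S$ that span all the rows in $S$, and let $T$ be the set of columns on which the chosen rows vanish.
Then $\nu(T)\ge1/2$, and $A$ vanishes on $S\times T$.

The data processing inequality gives $\KL(\mu\|\mu_0)\ge\mu(S)\log(1/\mu_0(S))-\log2$, and similarly for $T$.
By~\eqref{eq:budget},
\[
\mu_0(S)\,\nu_0(T)\ge\exp(-O(b\log d)).
\]
Finally, $b\log d=d^{119/240}\log d\lesssim d^{0.496}$.
\end{proof}

\subsection{Communication complexity and chromatic number}

\begin{proof}[Proof of Corollary~\ref{cor:cc}]
We use the reduction of Nisan and Wigderson~\cite{NW95}, in the form given in~\cite{Lov16}.
It states that if, for every $r$, each Boolean matrix of rank at most $r$ has a monochromatic rectangle of density at least $2^{-c(r)}$, then every Boolean matrix $A$ of rank $d$ satisfies
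\[
\CCx(A)\lesssim\log^2d+\sum_{0\le i\le\log_2d}c(d/2^i).
\]
By Theorem~\ref{thm:main} we may take $c(r)=O(r^{0.496})$, and the sum is then geometric.

Now let $A$ be the adjacency matrix of a graph.
An optimal protocol partitions $A$ into at most $2^{\CCx(A)}$ monochromatic rectangles.
Following~\cite{LS88}, color each vertex $x$ by the rectangle containing $(x,x)$.
If $x$ and $x'$ receive the same color, then $A_{xx'}=A_{xx}=0$, so the coloring is proper.
\end{proof}

\end{document}
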